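\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\D{{\mathcal D}}
\def\N{{\mathcal N}}
\def\ind{\operatorname{ind}}
\def\rad{\operatorname{rad}}
\def\cj{\triangleright}
\def\lla{\langle\!\langle}
\def\rra{\rangle\!\rangle}

\begin{document}
\title[Weyl Groups and Artin Groups of Singularities]{On Weyl Groups and Artin Groups Associated to Hypersurface Singularities of Large Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For simple, simple elliptic and cusp singularities, the Weyl group or its hyperbolic extension is the fundamental group of the discriminant complement modulo the squares of the meridians.
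We find the corresponding statement for every isolated hypersurface singularity of multiplicity at least twelve in two or more variables.
Exactly one more relation is needed, and it does not depend on the singularity: the tenth power of the Coxeter element of $x^5+y^5$ is trivial.
The same two relations define the monodromy group of the smooth projective hypersurfaces of any positive even dimension and any degree at least eleven.
\end{abstract}
\maketitle

\section{Introduction}

Our aim is to determine how the Weyl group of an isolated hypersurface singularity of large multiplicity is obtained from its Artin group.

The Milnor lattice $L(f)$, the vanishing cycles and the monodromy of a singularity $f$ form a generalized root system in the sense of K. Saito. Its Weyl group $W(f)$ is the monodromy group of an even-dimensional suspension. Its Artin group $G(f)$ is the fundamental group of the complement of the discriminant in a versal unfolding. The Picard--Lefschetz formula gives a surjection
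\begin{equation}\label{eq:mon}
G(f)\twoheadrightarrow \widetilde W(f),
\end{equation}
where $\widetilde W(f)$ is the hyperbolic extension of $W(f)$. This is a central extension, and it equals $W(f)$ when $L(f)$ is non-degenerate.

For simple singularities, Brieskorn \cite{Bri} shows that the kernel of \eqref{eq:mon} is normally generated by the square of a meridian. The same holds for simple elliptic and cusp singularities by the work of Looijenga \cite{Loo1} and van der Lek \cite{vdL}. Saito--Takebayashi \cite{ST} and Yamada \cite{Ya} in the elliptic case, and Shiraishi--Takahashi--Wada \cite{STW} in the cusp case, express both groups by generalized Coxeter relations. For the fourteen exceptional unimodal singularities, Looijenga \cite{Loo2} describes the discriminant complement by periods of K3 surfaces.

All these results rest on a uniformization of the discriminant complement, and none is available in general. Ebeling \cite{Eb} identifies $W(f)$ with an arithmetic group for all other singularities, and L\"onne \cite{Lo1} presents $G(f)$ for Brieskorn--Pham polynomials. For the projective analogue of \eqref{eq:mon}, Carlson--Toledo \cite{CT} prove that the kernel contains a non-abelian free group.

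We obtain the following. No condition is imposed on the Newton diagram, and the bound does not depend on the dimension.

\begin{thm}\label{main}
Let $n\ge2$ and let $f:(\CC^n,0)\to(\CC,0)$ be an isolated singularity of multiplicity at least $12$. There is a homomorphism $G(x^5+y^5)\to G(f)$, taking meridians to meridians, with the following property. If $c\in G(f)$ is the image of the Coxeter element and $g\in G(f)$ is a meridian, then \eqref{eq:mon} induces an isomorphism
\[
G(f)/\lla g^2,\ c^{10}\rra\cong\widetilde W(f).
\]
The kernel of \eqref{eq:mon} is not the normal closure of a single element.
\end{thm}

Here the Coxeter element is the loop around all the critical values of a Morsification. Both relations say that a Coxeter element has the order of the corresponding monodromy, the first for $A_1$ and the second for $x^5+y^5$.

\begin{cor}\label{proj}
Let $n\ge3$ be odd and $d\ge11$. Let $\Phi$ be the fundamental group of the space of smooth hypersurfaces of degree $d$ in $\PP^n$. The kernel of the action of $\Phi$ on the middle cohomology is normally generated by $g^2$ and $c^{10}$.
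\end{cor}

Let us describe the plan of the paper. The main point is that, modulo the two relations, a meridian is determined by its vanishing cycle. In Section~\ref{sec:conj} we show that this property survives the addition of a reflection which commutes with enough of the previous ones. In Section~\ref{sec:pham} we establish it for Fermat singularities. There the relation $c^{10}=1$ produces a group of translations like the one used for cusps in \cite{STW}. In Section~\ref{sec:polar} we pass from $h-\varepsilon z^{11}$ to an arbitrary $h$. Gabrielov \cite{Ga} computes intersection matrices from the polar curve by means of such deformations. We need relations among meridians instead, and we obtain them from a family of slit Riemann surfaces. Section~\ref{sec:end} completes the proofs.

We do not claim that the number $12$ is optimal, and we do not know whether $c^{10}$ is already central modulo $g^2$. The method leaves open the following extension.

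\begin{conj}
The conclusion of Theorem~\ref{main} holds for every isolated singularity of sufficiently large modality which deforms to $x^5+y^5$ plus a sum of squares.
\end{conj}

\section{Notations and terminologies}

We write $x\cj y=xyx^{-1}$. Two involutions $x,y$ {\it braid} if $x\cj y=y\cj x$. The {\it closure} of a subset $\Sigma$ of a group is the set of $\langle\Sigma\rangle$-conjugates of its elements.

\subsection{Lattices and Weyl groups}
A {\it lattice} $L$ is a free $\ZZ$-module of finite rank with an even symmetric bilinear form, possibly degenerate. Let $U$ be the hyperbolic plane, and let $\ind L$ be the largest $m$ with $U^m\subset L$. Any vector of $U^m$ can be moved into the first summand \cite{Wa}. Hence the kernel of a linear form on $L$ has index at least $\ind L-1$. Set
\[
\Delta(L):=\{\alpha\in L\mid(\alpha,\alpha)=2,\ (\alpha,L)=\ZZ\},\qquad s_\alpha(x):=x-(x,\alpha)\alpha .
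\]
If $e,e'$ is a standard basis of $U\subset L$ and $v\perp U$, then $v+e+me'\in\Delta(L)$ for a unique $m$. It follows that $\Delta(L)$ spans $L$ when $\ind L\ge2$.

Extend the form to $L\oplus L^*$ by evaluation, with $L^*$ isotropic.

\begin{defn}
Let $W(L)$ and $\widetilde W(L)$ be the groups generated by the $s_\alpha$, $\alpha\in\Delta(L)$, acting on $L$ and on $L\oplus L^*$ respectively. Define $\widehat W(L)$ by the following presentation by conjugation (cf. \cite{Kr}):
\begin{description}
\item[Generators] $\hat s_\alpha=\hat s_{-\alpha}$ for $\alpha\in\Delta(L)$,
\item[Relations] $\hat s_\alpha^2=1$ and $\hat s_\alpha\cj\hat s_\beta=\hat s_{s_\alpha(\beta)}$.
\end{description}
\end{defn}

The group $\widetilde W(L)$ acts on every quadratic space containing $L$, because $w(x)-x$ depends only on the linear form $(x,\cdot)|_L$, and does so linearly.

\begin{thm}[Ebeling \cite{Eb}]\label{ebeling}
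Let $\Delta\subset L$ be a spanning set of vectors of norm $2$ which is one orbit of the group generated by its reflections. If $\Delta$ contains $\Delta(M)$ for a sublattice $M\cong A_2\oplus U^2$, then $\Delta=\Delta(L)$. This hypothesis holds if $\Delta$ contains the vanishing cycles of $x^3+y^7$.
\end{thm}

The hypothesis also holds if $\Delta\supset\Delta(M)$ with $\ind M\ge4$, since $A_2\subset U^2$.

\subsection{Artin groups of singularities}
We refer to \cite{AGV} for this subsection. Adding squares of new variables does not change $G(f)$. We define $L(f)$ after making the number of variables congruent to $1$ modulo $4$, so that vanishing cycles have norm $2$. Their reflections generate $W(f)$ on $L(f)$ and $\widetilde W(f)$ on $L(f)\oplus L(f)^*$. All meridians of $G(f)$ are conjugate. If a singularity $h$ occurs in a small deformation of $f$, there are a homomorphism $G(h)\to G(f)$ preserving meridians and a compatible embedding $L(h)\subset L(f)$.

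The lattice $L(x^6+y^7)$ has signature $(24,6)$ and determinant $7$, so it has index $6$ by \cite[Corollary 1.13.5]{Ni}. The lattice $L(x^5+y^5)$ is non-degenerate of signature $(14,2)$, and the fifth power of the monodromy acts on it as $-1$.

Let $F$ be a small deformation of $f$ with regular value $0$, joined to the base point by a path outside the discriminant. Let $D\ni0$ be a closed disc with no critical value on its boundary. Denote by $R(F,D)$ the set of meridians on the disc $\{F'-t\mid t\in D\}$, where $F'$ is a Morsification of $F$. We use three standard facts.
\begin{itemize}
\item[(R1)] $R(F,D)$ is the closure of any distinguished system of meridians in $D$. The vanishing cycles of such a system are part of a basis of $L(f)$.
\item[(R2)] $R(F,D)$ is constant when $(F,D)$ and the path vary continuously.
\item[(R3)] Each critical point with value in $D$ determines one conjugacy class of $R(F,D)$ under $\langle R(F,D)\rangle$. This class is constant along a continuous family of critical points.
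\end{itemize}
In (R3) we may put the base point on $\partial D$, and then $0$ need not be regular.

\subsection{Standard sets of reflections}
Let $\Gamma$ be a quotient of $G(f)/\lla g^2\rra$ through which \eqref{eq:mon} factors. A {\it reflection} is the image of a meridian in $\Gamma$, and its {\it root} is the vanishing cycle, defined up to sign. We regard $R(F,D)$ as a set of reflections, and we write $R(h)$ for the set of reflections coming from $G(h)$. The lattice $L_R$ of a set $R$ of reflections is the span of its roots.

\begin{defn}
A closed set $R$ of reflections is {\it standard} if $\ind L_R\ge5$ and taking roots is a bijection $R\to\Delta(L_R)/\pm$.
\end{defn}

In this case we write $r_\alpha\in R$ for the element with root $\alpha$. Then $\hat s_\alpha\mapsto r_\alpha$ is a surjection $\widehat W(L_R)\to\langle R\rangle$. In particular, $r_\alpha$ and $r_\beta$ commute if $(\alpha,\beta)=0$ and braid if $(\alpha,\beta)=\pm1$. Theorem~\ref{ebeling} gives the following.

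\begin{lem}\label{subset}
Let $R'$ be a closed subset of a standard set. Suppose that $R'$ is one conjugacy class under $\langle R'\rangle$ and that its roots include $\Delta(M)$ for some $M$ with $\ind M\ge5$. Then $R'$ is standard. \qed
\end{lem}

\section{Presentations of Weyl groups by conjugation}\label{sec:conj}

In this section, we compare $\widehat W(L)$ with $\widetilde W(L)$ and give two criteria for enlarging a standard set. We begin with a general position argument of the kind used in homological stability (cf. \cite{Ch}).

Let $x$ be a vector of a quadratic space containing $L$, with $(x,L)=\ZZ$. Call $y_1,\dots,y_j\in x+L$ {\it independent} if $v\mapsto((y_i,v))_i$ maps $L$ onto $\ZZ^j$. Let $X(L,x)$ be the simplicial complex whose vertices are the $y\in x+L$ with $(y,y)=(x,x)$ and $(y,L)=\ZZ$. Its simplices are the independent sets whose differences have norm $2$. The two ends of an edge are exchanged by $s_\alpha$, where $\alpha\in\Delta(L)$ is their difference.

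\begin{prop}\label{complex}
If $\ind L\ge3$, then $X(L,x)$ is connected, so $\widetilde W(L)$ is transitive on its vertices. If $\ind L\ge5$, then $X(L,x)$ is simply connected.
\end{prop}

\begin{proof}
Let $y_1,\dots,y_j$ be vertices with $j<\ind L$. Choose a hyperbolic plane $\langle e,e'\rangle\subset L$ orthogonal to all of them. We make two observations.
\begin{itemize}
\item[(a)] The vertex $y_1+e$ can be added to any independent subset of the $y_i$ without destroying independence.
\item[(b)] If the $y_i$ are independent, they have a common neighbour $z$ which is independent from them. Indeed, choose $v\perp e,e'$ with $(y_i,y_1+v)=(x,x)-1$ for all $i$. Take $z=y_1+v+e+me'$, with $m$ such that $z-y_1$ has norm $2$.
\end{itemize}
For $j=2$ these imply connectedness.

Assume $\ind L\ge5$. Let $y_1,y_2$ be independent and put $K=L\cap y_1^\perp\cap y_2^\perp$. The common neighbours as in (b) are the vertices of the connected complex $X(K,z)$. Each edge of $X(K,z)$ spans a triangle with $y_1$ and with $y_2$. Hence the path $y_1,z,y_2$ has a well-defined homotopy class $[y_1y_2]$, which is the class of the edge if $y_1,y_2$ are adjacent.

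By (b), $[y_1y_2][y_2y_3]=[y_1y_3]$ for an independent triple. By (a), any product $[y_1y_2][y_2y_3][y_3y_4]$ is therefore equal to some $[y_1z][zy_4]$, and any closed product of length at most four is trivial. Thus every loop is trivial.
\end{proof}

\begin{lem}\label{stab}
Let $\ind L\ge5$ and $(\omega,L)=\ZZ$. Put $M=L\cap\omega^\perp$ and
\[
\Theta=\{\gamma\in L\mid(\gamma,\gamma)=2,\ (\gamma,\omega)=1,\ (\gamma,M)=\ZZ\}.
\]
Let $E$ be a group acting by isometries on a space containing $L$ and $\omega$. Suppose that $E$ is generated by a subgroup $H$, which fixes $\omega$ and preserves $L$, and by involutions $r_\gamma$, $\gamma\in\Theta$, acting as $s_\gamma$. Assume that
\begin{enumerate}
\item $h\cj r_\gamma=r_{h\gamma}$ for $h\in H$;
\item $r_\gamma\cj r_{\gamma'}\in H$ whenever $\omega,\omega-\gamma,\omega-\gamma'$ span a triangle of $X(L,\omega)$.
\end{enumerate}
Then $H$ is the stabilizer of $\omega$ in $E$. In particular, the stabilizer of $\omega$ in $\widehat W(L)$ is the image of $\widehat W(M)$.
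\end{lem}

\begin{proof}
Make $E/H$ a connected graph by joining $eH$ to $er_\gamma H$. The neighbours of $\omega$ are the vectors $\omega-\gamma$, $\gamma\in\Theta$. Hence $eH\mapsto e\omega$ is a covering of the $1$-skeleton of $X(L,\omega)$. In the situation of (2), put $h=r_\gamma\cj r_{\gamma'}$. Then $r_\gamma r_{\gamma'}H=hr_\gamma H=r_{h\gamma}H$, so $r_\gamma H$ and $r_{\gamma'}H$ are adjacent. Thus triangles lift to closed paths, and the covering is trivial by Proposition~\ref{complex}.

For $E=\widehat W(L)$ and $r_\gamma=\hat s_\gamma$, conditions (1) and (2) follow from the defining relations, and generation follows from Theorem~\ref{ebeling}.
\end{proof}

\begin{prop}\label{centre}
Let $\ind L\ge5$.
\begin{enumerate}
\item The kernel of $\widehat W(L)\to\widetilde W(L)$ is central of order at most two.
\item Let $M\subset L$ be non-degenerate of signature $(p,2)$. If $w\in\widehat W(L)$ acts as $-1$ on $M$ and as $1$ on its orthogonal complement in $L\oplus L^*$, then $w^2$ is a non-trivial element of this kernel.
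\end{enumerate}
\end{prop}

\begin{proof}
(1) An element acting trivially on $L$ commutes with the generators. Write $L=U^5\oplus L'$ and remove the vectors of a basis of $L'$ one at a time. By Lemma~\ref{stab}, the kernel for $U^5$ maps onto the kernel for $L$. So assume $L=U^5$.

The kernel lies in the subgroup $\widehat W^+$ of even words. By Proposition~\ref{complex} applied to a root, $\widehat W^+$ is generated by products $\hat s_\alpha\hat s_\beta$ with $\alpha,\beta$ adjacent. By observation (b), such a pair extends to a root system of type $A_4$. The product is then a $3$-cycle in an alternating group on five letters, so $\widehat W^+$ is perfect.

Its image $W^+$ in $SO(L)$ is the image of $\mathrm{Spin}_{5,5}(\ZZ)$. Indeed, a product of two roots in the Clifford algebra lies in this group. Conversely, the elementary generators act as Eichler transvections, which are products of elements $s_\alpha s_{\alpha+e}$ with $e$ isotropic and orthogonal to $\alpha$.

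The Steinberg group $\mathrm{St}=\mathrm{St}(D_5,\ZZ)$ is centrally closed \cite{Ste}, and it is an extension of $\mathrm{Spin}_{5,5}(\ZZ)$ by $\ZZ/2$ \cite{Be}. It is therefore the universal central extension of $W^+$, with kernel of order four, and it maps onto $\widehat W^+$. For orthogonal roots $\alpha,\beta$, let $a\in\mathrm{St}$ be a preimage of the involution $\hat s_\alpha\hat s_\beta$. Since $s_\alpha s_\beta$ is a rotation by $\pi$ in a definite plane, $a^2$ has non-trivial image in the universal cover of $SO^0(5,5)$. So $\mathrm{St}\to\widehat W^+$ is not injective, which proves (1).

(2) Let $L_\RR/\rad L_\RR$ have signature $(p',q')$. Let $O^+$ be the group of its isometries which preserve the orientation of the maximal negative subspaces. Consider the double cover of $O^+$ with maximal compact subgroup $O(p')\times\mathrm{Spin}(q')$. A maximal negative subspace orthogonal to $\alpha$ determines a lift $(s_\alpha,1)$ of $s_\alpha$. The lift does not depend on this subspace, because the set of choices is connected. These lifts satisfy the relations of $\widehat W(L)$. The $SO(q')$-component of $w$ is a rotation by $\pi$ in one plane, so $w^2$ maps to $(1,-1)$.
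\end{proof}

\begin{prop}\label{leaf}
Let $R$ be a standard set with lattice $M$. Let $g$ be a reflection with root $\gamma\notin M_\QQ$, and put $M_0=M\cap\gamma^\perp$. Assume that
\begin{enumerate}
\item $g$ commutes with $r_\alpha$ for all $\alpha\in\Delta(M_0)$;
\item $g$ braids with some $r_\beta\in R$ such that $(\beta,\gamma)=1$ and $(\beta,M_0)=\ZZ$.
\end{enumerate}
Then the closure of $R\cup\{g\}$ is standard.
\end{prop}

\begin{proof}
Put $L=M\oplus\ZZ\gamma$, $H=\langle R\rangle$ and $E=\langle H,g\rangle$. Choose $\omega\in L(f)^*_\QQ$ with $(\omega,M)=0$ and $(\omega,\gamma)=1$. The set $\Theta$ of Lemma~\ref{stab} is the vertex set of $X(M,\gamma)$, on which $H$ is transitive. By the last assertion of that lemma, applied to $M$ and $\gamma$, the stabilizer of $\gamma$ in $H$ is generated by the reflections in (1). Hence $r_{h\gamma}:=h\cj g$ is well defined for $h\in H$.

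The triangles of $X(L,\omega)$ on the edge $\{\omega,\omega-\gamma\}$ have third vertex $\omega-\gamma+\beta'$, where $\beta'$ is a vertex of $X(M_0,\beta)$. So all triangles at $\omega$ are $H$-equivalent to the one with $\beta'=\beta$. For this triangle we have $g\cj r_{\gamma-\beta}=g\cj(r_\beta\cj g)=r_\beta$. Lemma~\ref{stab} now shows that $H$ is the stabilizer of $\omega$ in $E$.

The closure of $R\cup\{g\}$ is one conjugacy class, and its roots form $\Delta(L)$ by Theorem~\ref{ebeling}. Fix $\alpha\in\Delta(M_0)$. It remains to show that an element $e\in E$ with $e\alpha=\pm\alpha$ commutes with $r_\alpha$. Multiplying by $r_\alpha$, we may assume $e\alpha=\alpha$.

Put $L'=L\cap\alpha^\perp$. Then $e\omega$ is a vertex of $X(L',\omega)$. The centralizer of $r_\alpha$ contains $g$ and the reflections of $R$ with roots in $\Delta(M\cap\alpha^\perp)$. Since $(\gamma,M\cap\alpha^\perp)=\ZZ$, Theorem~\ref{ebeling} shows that the group they generate acts as $\widetilde W(L')$. By Proposition~\ref{complex}, we may multiply $e$ by an element of this group so that $e\omega=\omega$. Then $e\in H$, and $e\cj r_\alpha=r_\alpha$ because $R$ is standard.
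\end{proof}

\begin{cor}\label{glue}
Let $R$ be standard with lattice $M$, and let $g$ be a reflection with root $\gamma\notin M_\QQ$. Let $R_1,\dots,R_l\subset R$ be standard sets whose lattices $M_i$ have sum $M$. Assume for each $i$ that
\begin{enumerate}
\item $R_i\cup\{g\}$ is contained in some standard set;
\item $M_1\cap M_i$ contains a sublattice $C_i$ with $\ind C_i\ge5$ and $(\gamma,C_i)=\ZZ$.
\end{enumerate}
Then the closure of $R\cup\{g\}$ is standard.
\end{cor}

\begin{proof}
By (1), $g$ commutes with $r_\alpha$ for $\alpha\in\Delta(M_i\cap\gamma^\perp)$. Each of these sets of roots is a single orbit. By (2), each meets the first one, and together they span $M_0=M\cap\gamma^\perp$. Theorem~\ref{ebeling} gives the first hypothesis of Proposition~\ref{leaf}.

For the second, take a hyperbolic plane $\langle e,e'\rangle\subset M_1\cap\gamma^\perp$ and a vector $v\in M_1$ orthogonal to it with $(v,\gamma)=1$. The root $\beta=v+e+me'$ has the required properties by (1).
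\end{proof}

\section{Weyl groups of Pham diagrams}\label{sec:pham}

In this section, we treat singularities $h=x_1^k+\dots+x_n^k+(\text{higher terms})$ with $k\ge11$ and $n\ge2$.

Join two distinct points of $\ZZ^n$ by an edge if their difference lies in $\pm\{0,1\}^n$. The {\it Pham diagram} of $\sum x_i^{k_i}$ is the induced graph on a box with $k_i-1$ points in the $i$-th direction. Its vertices, in lexicographic order, index a distinguished system of meridians $t_v$. For suitable signs, the roots $\alpha_v$ have product $1$ along edges and $0$ otherwise \cite{Ph,HL}.

\begin{thm}[L\"onne {\cite[Theorem 9.2]{Lo1}}]\label{lonne}
The group $G(\sum x_i^{k_i})$ is generated by the $t_v$, subject to the following relations:
\begin{itemize}
\item $t_ut_v=t_vt_u$ if $u,v$ are not adjacent;
\item $t_ut_vt_u=t_vt_ut_v$ if $u,v$ are adjacent;
\item $t_ut_vt_wt_u=t_vt_wt_ut_v$ if $u<v<w$ form a triangle.
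\end{itemize}
\end{thm}

Modulo squares, the last relation says that each vertex of a triangle commutes with the conjugate of the second by the third.

\begin{lem}\label{semi}
The group $G(h)$ has a distinguished system $t_v$, $v\in[0,k-2]^n$, satisfying these relations.
\end{lem}

\begin{proof}
Put $h_0=\sum x_i^k$, and let $S$ be the space of polynomials of degree less than $k$. For a general linear form $\ell$, the line $h_0+\CC\ell$ meets the bifurcation set only at $h_0$ \cite{HL}. Since $k\ge11$, the space $S$ realizes independently the jets which define the bifurcation strata of codimension at most two. So a general nearby parallel line in $h_0+S$ meets the bifurcation set of the versal unfolding transversally at smooth points.

The Zariski--van Kampen theorem then gives the same presentation for $G(h_0)$ and for the discriminant complement in $h_0+S$ (cf. \cite[\S4]{Lo2}). Thus the relations hold in a compact part of the latter. They persist when $h_0$ is replaced by $r^{-k}h(rx)$ with $r$ small.
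\end{proof}

We write $ij$ for the vertex $(i,j,0,\dots,0)$. By Theorem~\ref{lonne}, the box $[1,4]^2$ defines a homomorphism $G(x^5+y^5)\to G(h)$. The image of the Coxeter element is the lexicographic product
\begin{equation}\label{eq:c}
c:=\prod_{1\le i,j\le4}t_{ij}.
\end{equation}
Any order refining the product order gives the same element. The opposite convention for products inverts $c$ modulo squares, and so does not affect what follows. Since $x^5+y^5$ is homogeneous, $c^5$ is an orbit of the circle action on its unfolding. Hence $c^5$ commutes with all sixteen factors.

\begin{thm}\label{fermat}
If $c^{10}=1$ in $\Gamma$, then $R(h)$ is standard.
\end{thm}

The proof occupies the rest of this section, and we work in $\Gamma$. For a set $V$ of vertices, put $K_V=\langle t_v\mid v\in V\rangle$ and $M_V=\sum_{v\in V}\ZZ\alpha_v$.

\subsection{Admissible vertices}
Let $v\notin V$, and let $N$ be the set of its neighbours in $V$. An edge in $N$ is {\it separated} if some vertex of $V\setminus N$ is adjacent to exactly one of its ends. We call $v$ {\it admissible} for $V$ if $N$ and $V\setminus N$ are non-empty, $V$ and $V\setminus N$ are connected, and $N$ is connected by separated edges.

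In this case let $\Sigma_0$ consist of the $t_w$ for $w\in V\setminus N$ and the $t_u\cj t_{u'}$ for separated edges $uu'$. The following facts are immediate.
\begin{itemize}
\item $t_v$ commutes with $\Sigma_0$.
\item Any two elements of $\Sigma_0$ are linked by a chain of braiding pairs.
\item The roots $\alpha_w$ and $\alpha_u-\alpha_{u'}$ of $\Sigma_0$ span $M_0=M_V\cap\alpha_v^\perp$.
\item There is $b\in N$ with $(\alpha_b,M_0)=\ZZ$, and $K_V=\langle\Sigma_0,t_b\rangle$.
\end{itemize}

\begin{lem}\label{rod}
Let $J$ and $J\sqcup\{j\}$ be order ideals of $\ZZ_{\ge0}^{n-1}$, and let $E\subset J$ be the set of neighbours of $j$. Assume that $E\ne J$ and $l\ge2$. Then for $0\le i\le l$, the vertex $(i,j)$ is admissible for $V=([0,l]\times J)\cup([0,i-1]\times\{j\})$.
\end{lem}

\begin{proof}
The parts of $V$ with first coordinate at most $i-2$ and at least $i+1$ are connected, and not both are empty. The rods $[0,l]\times\{j''\}$ with $j''\in J\setminus E$ link them and contain the rest of $V\setminus N$. So $V\setminus N$ is connected.

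Let $j_0$ be the least element of $E$. If $i=0$, then $N=\{0\}\times E$, and $(1,j_0)$ separates the edges from $(0,j_0)$ to the other vertices of $N$.

If $i\ge1$, then $N=(\{i-1,i\}\times E)\cup\{(i-1,j)\}$. An edge from $(i-1,j_1)$ to $(i,j_2)$ with $j_1,j_2\in E$ is separated by $(i-2,j_1)$ or by $(i+1,j_2)$. These edges connect $\{i-1,i\}\times E$. Finally, choose adjacent elements $j'\in E$ and $j''\in J\setminus E$. Then $(i-1,j'')$ separates the edge from $(i-1,j')$ to $(i-1,j)$.
\end{proof}

\subsection{Translations}
A {\it translation map} on $V$ is a $K_V$-equivariant homomorphism $M_V\to\Gamma$, $\lambda\mapsto\tau_\lambda$, where $K_V$ acts on $\Gamma$ by conjugation. We extend such maps by the recursion used in \cite{ST} and \cite[\S3]{STW}.

\begin{lem}\label{extend}
Let $\tau$ be a translation map on $V$, and let $v$ be admissible for $V$. If $t_v$ commutes with $\tau_\eta$ for one root $\eta$ of the closure of $\Sigma_0$, then $\tau$ extends to $V\cup\{v\}$.
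\end{lem}

\begin{proof}
Write $g=t_v$, $r=t_b$, $\beta=\alpha_b$ and $\gamma=-\alpha_v$. The $\langle\Sigma_0\rangle$-orbit of $\eta$ spans $M_0$, so $g$ commutes with $\tau(M_0)$. Choose $\lambda\in M_0$ with $(\lambda,\beta)=-1$, and set $\tau_\gamma:=(rg)\cj\tau_\beta$.

The element $T=(gr)\cj\tau_\lambda=g\cj\tau_{\lambda+\beta}$ commutes with $r$, since $rgr=grg$. Conjugating $g\cj\tau_\beta=T\tau_\lambda^{-1}$ by $r$ gives $\tau_\gamma=T\tau_{\lambda+\beta}^{-1}$. Hence
\begin{equation}\label{eq:tau}
g\cj\tau_\beta=\tau_\gamma\tau_\beta .
\end{equation}
The abelian group $g\cj\tau(M_V)$ contains $\tau(M_0)$ and $\tau_\gamma\tau_\beta$. The abelian group $(rg)\cj\tau(M_V)$ contains $\tau_\gamma$ and $\tau_{\lambda+\beta}$. So $\tau_\gamma$ commutes with $\tau(M_V)$, and $\tau$ extends to a homomorphism.

It is equivariant for $g$ by \eqref{eq:tau} and $g^2=1$. It is equivariant for $r$ because $r\cj\tau_\gamma=g\cj\tau_\beta$. An element of $\langle\Sigma_0\rangle$ commutes with $g$ and fixes $\beta$ modulo $M_0$, so it fixes $\tau_\gamma=(g\cj\tau_\beta)\tau_\beta^{-1}$.
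\end{proof}

The next lemma is the only place where we use $c^{10}=1$. Put $u=t_{00}$, $u_j=c^j\cj u$ and $d_j=c^j\cj t_{11}$.

\begin{lem}\label{twin}
The reflections $u$ and $u':=u_5$ commute.
\end{lem}

\begin{proof}
For $1\le i\le3$, write $c=Ac'B$. Here $c'$ is the product over the square $[i,i+1]^2$, and $A$ is the product over the rest of $[1,i+1]^2$. Then $B$ commutes with $t_{ii}$ and $A$ commutes with $t_{i+1,i+1}$. The triangle relations give $c'\cj t_{ii}=t_{i+1,i+1}$. Hence $d_0,\dots,d_3$ are $t_{11},\dots,t_{44}$. Moreover $d_{j+5}=d_j$.

Clearly $u_1=d_0\cj u$. Conjugating by powers of $c$, we see that $u_{j+1}=d_j\cj u_j$, that $d_j$ braids with $u_j$ and $u_{j+1}$, and that $u_j$ commutes with $d_{j+1},d_{j+2},d_{j+3}$.

The elements $d_1,\dots,d_4$ satisfy the relations of type $A_4$. Put
\[
\sigma:=(d_4d_3d_2)\cj d_1=(d_1d_2d_3)\cj d_4 .
\]
The first expression shows that $\sigma$ braids with $u_1$ and that $u_5=\sigma\cj u_1=(\sigma d_0)\cj u$. The second shows that $\sigma$ braids with $u$, because $d_4=d_{-1}$.

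Since $c^5$ commutes with $\sigma d_0$, we get $u=u_{10}=(\sigma d_0)^2\cj u$. In other words, $(d_0\sigma d_0)\cj u=\sigma\cj u$. Both $\sigma$ and $d_0\sigma d_0$ braid with $u$, so $u\cj(d_0\sigma d_0)=u\cj\sigma$. Thus $d_0$ commutes with $\sigma$, and therefore $u=u_1\cj d_0$ commutes with $u_5=u_1\cj\sigma$.
\end{proof}

\begin{lem}\label{core}
The closure of the set of $t_v$ with $v\in Q:=[4,8]\times[4,9]$ is standard.
\end{lem}

\begin{proof}
The reflections $u$ and $u'=c^5\cj u$ have the same relations with the factors of $c$. By Lemma~\ref{twin}, the elements
\[
u,\ u';\quad t_{11},\ t_{22},\ t_{33}\cj t_{44},\ t_{44};\quad t_{43},\ t_{34}
\]
satisfy the Coxeter relations of affine type $D_7$. Omitting $u'$ leaves generators of $K_{V_0}\cong W(D_7)$, where $V_0=\{00,11,22,33,44,43,34\}$. We obtain a translation map on $V_0$ with $u'=\tau_\theta r_\theta$. Here $\theta$ is the highest root and $r_\theta\in K_{V_0}$ is its reflection.

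{\it Step 1: a translation commuting with $Q\setminus\{44\}$.}
Write $c=At_{34}t_{43}t_{44}$ and put $\zeta=A^{-1}\cj t_{11}$. We have $d_4=c^{-1}\cj t_{11}$ and $u'=u_4\cj d_4$ with $u_4\in K_{V_0}$. So $\zeta$ is $K_{V_0}$-conjugate to $u'$. Hence $\zeta=\tau_\eta r_\eta$ for a root $\eta$ of $D_7$ which pairs with $M_{V_0}$ as the root of $\zeta$ does, up to sign.

Applying the reflections in turn shows that the root of $\zeta$ is $\sum(-1)^{i+j}\alpha_{ij}$, summed over the thirteen factors of $A$. Its products with the vertices of $V_0$, in the order listed, are $1,1,0,1,1,1,1$. Therefore $\eta=\pm(\alpha_{11}-\alpha_{22}+\alpha_{33})$. It follows that $\tau_\eta=\zeta r_\eta$ is a word in these thirteen factors, so it commutes with $t_v$ for $v\in Q\setminus\{44\}$.

{\it Step 2: extension to $Q$.}
Add the vertices $45,55,54,65,64,\dots,85,84$ to $V_0$ in this order. In each case $V\setminus N$ is connected, and the following table shows that the vertex is admissible. In it, $i\ge6$.
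\[
\begin{array}{c|c|c}
v&N&\text{separating vertices}\\\hline
45&34,\ 44&43\\
55&44,\ 45&33\\
54&43,\ 44,\ 55&34,\ 33\\
(i,5)&(i-1,4),\ (i-1,5)&(i-2,5)\\
(i,4)&(i-1,4),\ (i,5)&(i-2,4)
\end{array}
\]
Then add the other rows of $Q$ as in Lemma~\ref{rod}; the part $V_0$ stays attached through $44$. The vertices $11,22,33$ always lie in $V\setminus N$. By Step 1 and Lemma~\ref{extend}, $\tau$ extends to $V_1=V_0\cup Q$.

{\it Step 3: recovering a reflection from its root.}
The element $x=t_{04}$ commutes with $K_{V_1}$. We claim that it braids with $u'=u_4\cj d_4$, or equivalently with $d_4=c\cj t_{44}$. Write $c=A't_{14}t_{24}t_{34}t_{44}$ and $r=(t_{24}t_{34})\cj t_{44}$. Then
\[
d_4=(A't_{14})\cj r=(A'r)\cj t_{14}.
\]
Since $A'r$ commutes with $x$, the claim follows.

Consequently $\tau_\theta\cj x=u'\cj x=x\cj u'$, which gives
\[
r_\theta=u'\tau_\theta=\bigl((x\tau_\theta)\cj x\bigr)\tau_\theta .
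\]
Conjugating by $w\in K_{V_1}$ shows that $w\cj r_\theta$ depends only on $w\theta$. Replacing $w$ by $wr_\theta$, we see that it depends only on $\pm w\theta$. Every reflection in the closure under consideration has this form. Finally, $Q$ is the Pham diagram of $x^6+y^7$. So $\ind M_Q=6$, and all of $\Delta(M_Q)$ occurs by Theorem~\ref{ebeling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fermat}]
Enlarge $Q$ first to $[0,k-2]\times[4,9]$, then to $[0,k-2]^2$, and then to $[0,k-2]^n$. By Lemma~\ref{rod} and the symmetry $v\mapsto-v$ of the graph, this can be done by adding admissible vertices. At each step $V\setminus N$ contains a $2\times6$ box, which is the Pham diagram of $x^3+y^7$. By Theorem~\ref{ebeling}, the roots of the closure of $\Sigma_0$ form $\Delta(M_0)$. Hence Proposition~\ref{leaf} applies at each step, starting from Lemma~\ref{core}.
\end{proof}

\section{Polar curves and slit surfaces}\label{sec:polar}

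In this section, we show that standardness passes from $h-\varepsilon z^k$ to $h$. From now on $k=11$.

\begin{thm}\label{step}
Let $h$ be an isolated singularity of multiplicity at least $k$ in $n\ge2$ variables. Let $z$ be a linear form such that $h|_{z=0}$ has an isolated singularity. For all sufficiently small $\varepsilon>0$ and for every $\Gamma$, if $R(h-\varepsilon z^k)$ is standard, then so is $R(h)$.
\end{thm}

Only finitely many compact families of polynomials occur in the proof. We take $\varepsilon$ small enough for all of them.

\subsection{A limit of critical values}
Choose coordinates $(x,z)$. The polar curve $\{\partial_xh=0\}$ is a complete intersection, finite over the $z$-line. Let $e_i$ be the multiplicities of its branches, and parametrize them so that
\[
z=w^{s_i},\qquad h=h_i(w)=\omega_iw^{\nu_is_i}+\cdots,\qquad\omega_i\ne0,\quad\nu_i>1 .
\]
For a small polynomial $q$, the critical points of $h-q(z)$ are the zeros of $dh_i/dz-q'(z)$ on the branches, counted $e_i$ times.

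In particular, the critical points of $h-\varepsilon z^k$ other than the origin lie on the branches with $\nu_i>k$. Their values have order $\varepsilon^{\nu_i/(\nu_i-k)}$. Concentric discs thus give an increasing chain of sets from $R(h-\varepsilon z^k)$ to $R(h)$, with one step for each exponent $\nu>k$. Fix such a $\nu$, and let $R^-\subset R^+$ be the corresponding step. It suffices to prove that {\it if $R^-$ is standard, then so is $R^+$}.

Put $\kappa=\nu-k$ and $\rho=\varepsilon^{1/\kappa}$. Let $P$ be the space of monic polynomials $p(y)$ of degree $k$, and set
\[
F_p:=h-\rho^\nu p(z/\rho).
\]
Define a multiset $\Lambda(p)$, depending continuously on $p$, by taking $e_i$ copies of the following numbers for each branch:
\begin{itemize}
\item if $\nu_i<\nu$, the number $-p(0)$, repeated $(\nu_i-1)s_i$ times;
\item if $\nu_i=\nu$, the values of $\omega_iw^{\nu s_i}-p(w^{s_i})$ at the zeros $w$ of $\nu\omega_iw^{(\nu-1)s_i}-p'(w^{s_i})$;
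\item if $\nu_i>\nu$, the same with $\omega_i$ replaced by $0$.
\end{itemize}

\begin{lem}\label{limit}
As $\rho\to0$, some critical values of $\rho^{-\nu}F_p$ tend to infinity and the others converge to $\Lambda(p)$, locally uniformly in $p$.
\end{lem}

\begin{proof}
Substitute $z=\rho y$ and apply Rouch\'e's theorem on each branch. If $\nu_i=\nu$, all critical points converge to those in the definition. If $\nu_i<\nu$, all tend to $y=0$, and at these points $\rho^{-\nu}h_i=(1+o(1))\,yp'(y)/\nu_i\to0$. If $\nu_i>\nu$, then $(k-1)s_i$ of them converge to those in the definition. The others have $y\to\infty$, with rescaled value $(k/\nu_i-1+o(1))y^k$.
\end{proof}

Put $\D=\{p\in P\mid0\in\Lambda(p)\}$, and fix a base point of $P\setminus\D$ close to $y^k$. Through $p\mapsto F_p$, loops in $P\setminus\D$ give elements of $\Gamma$.

An {\it approach} is a path $\lambda$ in $P$ from the base point which meets $\D$ only at its end $p_0$. Set $R(\lambda):=R(F_p,\rho^\nu D)$. Here $D$ is a disc about $0$ containing no non-zero element of $\Lambda(p_0)$, and $p$ is a point of $\lambda$ near its end. Lemma~\ref{limit} and (R2) give the following.
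\begin{itemize}
\item[(A1)] $R(\lambda)$ is constant under a homotopy of approaches during which the multiplicity of $0$ in $\Lambda(p_0)$ is constant.
\item[(A2)] Let $\N$ be a ball about $p_0$ on which $\Lambda$ avoids $\partial D$; we call such a ball {\it small}. If $\lambda'$ differs from $\lambda$ only in a final part inside $\N$, then $R(\lambda')\subset R(\lambda)$. Loops in $\N\setminus\D$, reached along $\lambda$, belong to $\langle R(\lambda)\rangle$.
\end{itemize}
For the last assertion, note that the fundamental group of the discriminant complement in $\{F_p-t\mid p\in\N,\ t\in\rho^\nu D\}$ is generated by a general disc of this family.

Let $\N_0$ be a small ball about $y^k$ containing the base point. Then $R^-$ is given by any approach to $y^k$ inside $\N_0$. The set $R^+$ is given by a disc containing all of $\Lambda(y^k)$.

\subsection{Slit surfaces}
Let $C=\CC/2\pi\sqrt{-1}\,\kappa\ZZ$, with coordinate $\xi$ and {\it height} $\operatorname{Re}\xi$. Call $m\in C$ {\it marked} if $e^m\in\omega_ie^{2\pi\sqrt{-1}\nu\ZZ}$ for some $i$ with $\nu_i=\nu$. There are finitely many marked points.

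Fix $v\in\CC$ with $\operatorname{Re}v>0$, and call the lines $\xi+\RR v$ {\it leaves}. We choose $v$ so that, in the quotient $\CC/(2\pi\sqrt{-1}\,\kappa/k)\ZZ$, distinct images of marked points lie on distinct leaves. A {\it slit} is an embedded arc in a thin strip about a leaf, which starts at a point called its {\it tip} and eventually runs upwards along a leaf.

Suppose that $j\le k$ disjoint slits are given. For each of them, cut a copy of $\CC/2\pi\sqrt{-1}\,\ZZ$ along the same arc and glue it crosswise to $C$. Filling in the ends, we obtain a sphere. The form $d\xi$ has simple poles on it, with residue $\kappa$ at the lower end of $C$, residue $1$ at the other $j$ lower ends, and residue $-\kappa-j$ at the upper end.

Let $y$ be the coordinate which vanishes at the upper end and is asymptotic to $e^{-\xi/\kappa}$ at the lower end of $C$. Let $p\in P$ be $y^{k-j}$ times the monic polynomial vanishing at the other lower ends. Then
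\[
e^\xi=p(y)/y^\nu,
\]
and the tips are the critical values of $\log(p/y^\nu)$. The polynomial $p$ varies continuously with the slits. For $j=k$, the tips are local coordinates on $P$.

For $j=k$, the roots of $p$ are simple and non-zero. Hence $0\in\Lambda(p)$ exactly when some $\omega_iy^\nu-p(y)$ with $\nu_i=\nu$ has a double zero, that is, when some tip is marked. A tip near a marked point $m$ contributes one small number to $\Lambda(p)$, which vanishes exactly when the tip is $m$. Its multiplicity $e(m)$ depends only on $m$.

Let $p_A$ be the polynomial of a set $A$ of slits. We need the following property.
\begin{itemize}
\item[(S)] If a slit surface contains the part below height $T$ of the surface of $A$, compatibly with $\xi$, then its polynomial is close to $p_A$ for large $T$.
\end{itemize}
Indeed, as $T\to\infty$, the coordinates $y$ give univalent functions on domains exhausting $\PP^1\setminus\{0\}$. They are normalized at $\infty$ and omit $0$, so they form a normal family whose only limit is the identity. The remaining roots lie outside their images, and so tend to $0$.

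Choose $T$ above all marked points, and so large that (S) for $A=\emptyset$ places the polynomial in $\N_0$. A {\it configuration} consists of $k$ straight slits on distinct leaves with tips at height at least $T$, together with a path in $\N_0\setminus\D$ from the base point. It defines two kinds of approaches.
\begin{itemize}
\item For a set $A$ of one or two slits, raise all the other tips to infinity along their leaves. This approach ends at $p_A$ and defines a set $I_A$.
\item If a slit lies on the leaf of a marked point $m$, lower its tip to $m$. This defines a set $B_m$.
\end{itemize}
By (A1) and (A2), we have $I_{\{a,a'\}}\subset I_{\{a\}}\subset R^-$. The possible positions of the other $k-1$ slits form a connected space, so $B_m$ is independent of the configuration up to conjugation by $\langle R^-\rangle$.

\begin{lem}\label{generate}
The set $R^+$ is the closure of $R^-\cup\bigcup_mB_m$, and $L_{R^+}=L_{R^-}\oplus\bigoplus_mL_{B_m}$ as modules.
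\end{lem}

\begin{proof}
By symmetry, straight slits with tips $\xi+2\pi\sqrt{-1}\,\kappa l/k$, $0\le l<k$, give $p=y^k-t$, where $t$ is a constant multiple of $e^{-k\xi/\kappa}$. These $F_p$ differ from $h-\varepsilon z^k$ by constants. Lower all $k$ tips together until one of them is marked. By the choice of $v$, we obtain disjoint spirals from a small circle in the $t$-plane to the non-zero points of $\D$ on this line. By (R1), $R^+$ is the closure of $R^-$ and the sets given by these approaches. Every marked point occurs as a tip at the end of exactly one spiral. So the rank increases by $\sum_me(m)$.

Near the end of a spiral, choose $p'$ such that the small elements of $\Lambda(p')$ coming from different tips are distinct. On the line $p'-t$, (R1) expresses the set of this spiral as the closure of sets $R(\lambda)$, one for each of its marked tips $m$. Here $\lambda$ ends with only that tip marked. Along $\lambda$ the tips move in disjoint thin strips. We may therefore contract the motion of the other tips and straighten that of the remaining one. By (A1), $R(\lambda)$ is a conjugate of $B_m$ under $\langle R^-\rangle$.

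This proves the first assertion. The lattices therefore span $L_{R^+}$, and the sum is direct by the count of ranks.
\end{proof}

From here on we assume that $R^-$ is standard.

\begin{lem}\label{inner}
Each $I_A$ is standard. For distinct slits $a,a'$, the lattices of $I_{\{a\}}$ and $I_{\{a'\}}$ have sum $L_{R^-}$.
\end{lem}

\begin{proof}
The critical points of $F_{p_A}$ which contribute to $I_A$ are the origin and points $w_0$ on branches with $\nu_i<\nu$, where $z=o(\rho)$. Let $w$ move along the segment from $w_0$ to $0$. Then $w$ is a critical point of $F_{p_A}-\ell(w)z$, where
\[
\ell(w)=(dh_i/dz)(w)-\rho^{\nu-1}p_A'(z/\rho).
\]
The second term is $o(\rho^{\nu-1})$, since $p_A'(0)=0$. So is the first, because the two terms agree at $w_0$. This family thus corresponds to polynomials $p_A+o(1)y$ in a small ball about $p_A$. By (R3), $I_A$ is one conjugacy class.

The singularity of $F_{p_A}$ at the origin has multiplicity at least $9$. It deforms to a semi-quasi-homogeneous singularity with principal part $x_1^6+x_2^7+x_3^2+\dots+x_n^2$. Lemma~\ref{subset} now shows that $I_A$ is standard.

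For the second assertion, marked points play no role. By (A1), we may deform the configuration inside $\N_0$ until $v=1$, the slits $a,a'$ are opposite and very high, and the others are much higher. By reflection symmetry,
\[
p_{\{a,a'\}}=y^{k-2}(y-r)(y-r'),\qquad r<0<r',
\]
with $r,r'$ small, and raising either slit sends its root to $0$. As $k$ is odd, the two non-zero critical values of this polynomial have opposite signs.

Since $\nu>k$, the terms $\omega_iy^\nu$ are negligible at this scale. So the critical values belonging to $R^-$ form three clusters along the real axis, with the middle one at $0$. Raising $a$ merges one outer cluster with the middle one, while the other stays on its own side. Raising $a'$ merges the other outer cluster in the same way. Hence $I_{\{a\}}\cup I_{\{a'\}}$ contains a distinguished system for $R^-$.
\end{proof}

Call a configuration {\it adapted} to $m$ if it has four consecutive slits $a,b',b,a'$ on very close leaves, with $b$ on the leaf of $m$. Since $k\ge8$, there is a configuration adapted to any two given marked points. The next lemma is the key to the proof: it places the new reflections in a conjugate of the old set.

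\begin{lem}\label{square}
Take a configuration adapted to one or two marked points. Let $A$ contain exactly one of the outer slits $a,a'$ for each of them. Then $I_A$ and the corresponding sets $B_m$ lie in one $\Gamma$-conjugate of $R^-$.
\end{lem}

\begin{proof}
Move each tip in $A$ down its leaf, across beneath $m$, and up to height $T$ just beyond the pair $b',b$. Let it drag its slit behind it. This is a path $\eta$ in $P\setminus\D$, at the end of which each slit of $A$ is U-shaped and encloses $m$.

Crossing such a slit from the outside leads to the inside of the U on the attached cylinder. So the outside of the U's on $C$ and their insides on the attached cylinders together form a copy of the half-cylinder of $C$ below height $T$. This remains true when a slit $b$ is lowered to $m$, since that changes only the inside of the U on $C$. By (S), all these polynomials lie in $\N_0$.

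Let $R'$ be given by $\eta$ followed by an approach to $y^k$ inside $\N_0$. It is a conjugate of $R^-$. Now follow $\eta$ up to time $\tau$, and then lower $b$ to $m$. The slits stay disjoint and exactly one tip ends at a marked point, so this is a homotopy as in (A1). It gives $B_m$ for $\tau=0$, and a subset of $R'$ at the final time by (A2). Raising all slits outside $A$, instead of lowering $b$, shows in the same way that $I_A\subset R'$.
\end{proof}

\begin{lem}\label{unimodular}
Take a configuration adapted to $m$, and a set $A$ of one or two slits other than $b,b'$. Then $(\gamma,L_{I_A})=\ZZ$ for every root $\gamma$ of $B_m$.
\end{lem}

\begin{proof}
Write $B=B_m$ and $M=L_{I_A}$. Keep the slits of $A$ fixed. Choose $T'$ so large that (S) places the polynomial in a small ball about $p_A$. Raise $b$ to height $T'$ and the remaining slits still higher. Shift $b'$ and $b$ slightly so that $b'$ lies on the leaf of $m$, and let $B'$ be the set obtained by lowering $b'$.

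Lead the tip of $b$ along a thin U around $m$ back to height $T'$, and close its path beneath the tip of $b'$. This gives a loop $\pi$ around the end of the approach defining $B$, so $\pi\in\langle B\rangle$ by (A2). The homotopy in the proof of Lemma~\ref{square}, with $p_A$ and $T'$ in place of $y^k$ and $T$, shows that $B'\subset\pi\cj I_A$. Hence
\[
M\oplus L_{B'}\subset M\oplus(\pi-1)M\subset M\oplus L_B .
\]
By (R1) and Lemma~\ref{generate}, the outer terms are primitive sublattices of the same rank. So $(\pi-1)M=L_B$.

The map $\pi-1$ factors as $M\to L_B^*\to L_B$, where the first map is the pairing. As $L_B^*$ and $L_B$ have the same rank, the first map is onto. The assertion follows, since $\gamma$ is primitive in $L_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{step}]
Let $g\in B_m$, in a configuration adapted to $m$. Apply Corollary~\ref{glue} to $R^-$ with $R_1=I_{\{a\}}$ and $R_2=I_{\{a'\}}$, taking for $C_1=C_2$ the lattice of $I_{\{a,a'\}}$. Its hypotheses hold by Lemmas~\ref{generate}--\ref{unimodular}. So the closure of $R^-\cup\{g\}$ is standard.

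Let $g_1,\dots,g_N$ be the union of distinguished systems of the $B_m$. Their roots are linearly independent modulo $L_{R^-}$. Assume by induction that the closure $R$ of $R^-\cup\{g_1,\dots,g_{j-1}\}$ is standard.

For each $i<j$, choose a configuration adapted to the marked points of $g_i$ and $g_j$, which may coincide. Choose $A$ as in Lemma~\ref{square}. After a conjugation by $\langle R^-\rangle$, we obtain a standard set $I_i\subset R^-$ and an $\langle R^-\rangle$-conjugate $g_i'$ of $g_i$ such that $I_i\cup\{g_i',g_j\}$ lies in a standard set. By Lemma~\ref{unimodular}, the roots of $g_i'$ and $g_j$ both pair with $L_{I_i}$ onto $\ZZ$. In particular $g_i'$ braids with an element of $I_i$. So the closure $R_i'\subset R$ of $I_i\cup\{g_i'\}$ is standard by Lemma~\ref{subset}.

The lattices of $R^-,R_1',\dots,R_{j-1}'$ have sum $L_R$. Corollary~\ref{glue} applies to these sets and $g_j$, with $R^-$ as the first set. Hence the closure of $R\cup\{g_j\}$ is standard. By induction and Lemma~\ref{generate}, $R^+$ is standard.
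\end{proof}

\section{Weyl groups as quotients of Artin groups}\label{sec:end}

In this section, we deduce the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
Put $h_0=f$. For $i=1,\dots,n$, set $h_i=h_{i-1}-\varepsilon_iz_i^{11}$, where $z_i$ is a general linear form and $\varepsilon_i$ is as in Theorem~\ref{step}. The $z_i$ are coordinates, and $f$ has multiplicity at least $12$. So $h_n$ has the form treated in Section~\ref{sec:pham}. Let $c\in G(f)$ be the image of the element \eqref{eq:c} of $G(h_n)$.

Write $L=L(f)$. The element $c^5$ acts as $-1$ on the sublattice $L(x^5+y^5)$, of signature $(14,2)$, and as $1$ on its orthogonal complement in $L\oplus L^*$. Hence \eqref{eq:mon} factors through $\Gamma:=G(f)/\lla g^2,c^{10}\rra$.

By Theorem~\ref{fermat}, $R(h_n)$ is standard in $\Gamma$. By Theorem~\ref{step}, so are $R(h_{n-1}),\dots,R(h_0)$. We obtain surjections
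\[
\widehat W(L)\twoheadrightarrow\Gamma\twoheadrightarrow\widetilde W(L)=\widetilde W(f).
\]
Let $\hat c\in\widehat W(L)$ be the product of generators corresponding to \eqref{eq:c}. By Proposition~\ref{centre}, the kernel of the composite is generated by $\hat c^{10}$. This element is trivial in $\Gamma$, so $\Gamma\cong\widetilde W(f)$.

For the last assertion, recall that the Zariski--van Kampen relations of $G(f)$ are equalities between conjugates of generators. So there is a homomorphism $G(f)\to\widehat W(L)$ sending a meridian with root $\alpha$ to $\hat s_\alpha$. Together with the linking number with the discriminant, it gives a conjugation invariant homomorphism from the kernel of \eqref{eq:mon} to $\ZZ\times\ZZ/2$. This sends $g^2$ to $(2,0)$ and $c^{10}$ to $(160,1)$. Its image is not cyclic, so the kernel is not the normal closure of one element.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{proj}]
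Let $f=x_1^d+\dots+x_n^d$ and $L=L(f)$. Up to the sign of the form, the vanishing lattice of the projective hypersurface is $\bar L=L/\rad L$. By the main theorem of \cite{Lo2}, $\Phi$ is a quotient of $G(f)$ in which each $t_v$ commutes with $(t_v^{-1}\delta)^{d-1}$, where $\delta$ is the Coxeter element of $f$.

By Theorem~\ref{fermat}, the group $\bar\Phi=\Phi/\lla g^2,c^{10}\rra$ is a quotient of $\widehat W(L)$. Write $r_\alpha$ for the image of $\hat s_\alpha$. The Weyl group is transitive on $\Delta(L)$ and fixes the radical. So the set of $\lambda\in\rad L$ with $r_{\alpha+\lambda}=r_\alpha$ does not depend on $\alpha$, and it is a subgroup $L_0$.

By \cite{Ph}, $L$ is the $n$-th tensor power of the augmentation ideal of $\ZZ[\ZZ/d]$. The element $\delta$ acts as a diagonal generator, and $\rad L=L^\delta$. For $\alpha=\alpha_v$, the roots $\delta^j\alpha$ form a cycle of length $d$ in which neighbours have product $-1$ and other pairs are orthogonal. Hence
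\[
(s_\alpha\delta)^{d-1}\alpha=s_\alpha s_{\delta\alpha}\cdots s_{\delta^{d-2}\alpha}(\delta^{d-1}\alpha)=\alpha+\sum_{j=0}^{d-1}\delta^j\alpha .
\]
So $L_0$ contains the image of the norm map. By dimension shifting in Tate cohomology, $\widehat H^0(\ZZ/d,L)=\widehat H^{-n}(\ZZ/d,\ZZ)=0$ for odd $n$. Therefore $L_0=\rad L$, and $\bar\Phi$ is a quotient of $\widehat W(\bar L)$ in which $\hat c^{10}$ is trivial. Proposition~\ref{centre} gives $\bar\Phi\cong\widetilde W(\bar L)=W(\bar L)$, which is the monodromy group.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, {\it Singularities of differentiable maps}, Vol. II, Birkh\"auser, 1988.
\bibitem{Be} H. Behr, {\it Explizite Pr\"asentation von Chevalleygruppen \"uber $\ZZ$}, Math. Z. 141 (1975).
\bibitem{Bri} E. Brieskorn, {\it Die Fundamentalgruppe des Raumes der regul\"aren Orbits einer endlichen komplexen Spiegelungsgruppe}, Invent. Math. 12 (1971).
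\bibitem{CT} J. Carlson and D. Toledo, {\it Discriminant complements and kernels of monodromy representations}, Duke Math. J. 97 (1999).
\bibitem{Ch} R. Charney, {\it A generalization of a theorem of Vogtmann}, J. Pure Appl. Algebra 44 (1987).
\bibitem{Eb} W. Ebeling, {\it An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. 77 (1984).
\bibitem{Ga} A. M. Gabrielov, {\it Polar curves and intersection matrices of singularities}, Invent. Math. 54 (1979).
\bibitem{HL} A. Hefez and F. Lazzeri, {\it The intersection matrix of Brieskorn singularities}, Invent. Math. 25 (1974).
\bibitem{Kr} Ya. Krylyuk, {\it On automorphisms and isomorphisms of quasi-simple Lie algebras}, J. Math. Sci. 100 (2000).
\bibitem{vdL} H. van der Lek, {\it The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.
\bibitem{Lo1} M. L\"onne, {\it Braid monodromy of hypersurface singularities}, Habilitationsschrift, arXiv:math/0602371.
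\bibitem{Lo2} M. L\"onne, {\it Fundamental groups of projective discriminant complements}, Duke Math. J. 150 (2009); arXiv:math/0608346.
\bibitem{Loo1} E. Looijenga, {\it Rational surfaces with an anti-canonical cycle}, Ann. of Math. 114 (1981).
\bibitem{Loo2} E. Looijenga, {\it The smoothing components of a triangle singularity. II}, Math. Ann. 269 (1984).
\bibitem{Ni} V. V. Nikulin, {\it Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. 14 (1980).
\bibitem{Ph} F. Pham, {\it Formules de Picard--Lefschetz g\'en\'eralis\'ees et ramification des int\'egrales}, Bull. Soc. Math. France 93 (1965).
\bibitem{ST} K. Saito and T. Takebayashi, {\it Extended affine root systems III}, Publ. RIMS 33 (1997).
\bibitem{STW} Y. Shiraishi, A. Takahashi and K. Wada, {\it On Weyl groups and Artin groups associated to orbifold projective lines}, J. Algebra 453 (2016); arXiv:1401.4631.
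\bibitem{Ste} M. R. Stein, {\it Generators, relations and coverings of Chevalley groups over commutative rings}, Amer. J. Math. 93 (1971).
\bibitem{Wa} C. T. C. Wall, {\it On the orthogonal groups of unimodular quadratic forms}, Math. Ann. 147 (1962).
\bibitem{Ya} H. Yamada, {\it Elliptic root system and elliptic Artin group}, Publ. RIMS 36 (2000).
\end{thebibliography}
\end{document}
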